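\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tors}{\mathrm{tors}}
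\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}

\begin{document}

\title[Euler Characteristic Bounds for Mordell--Lang]{Euler Characteristic Bounds in the Mordell--Lang Problem\\ via Conormal Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of points of a subvariety $X$ of an abelian variety that lie in a group of finite rank, linearly in the degree of the Gauss map of $X$. For smooth $X$ this degree is the absolute value of the Euler characteristic. The bound is explicit, involves no polarization, and is polynomial in the rank $\rho$. It holds for Hodge generic abelian varieties of dimension $g$ with at least $2g+\rho$ moduli. On a very general abelian variety of any dimension $g\geq 3$ we obtain an absolute constant: a smooth proper subvariety $X$ contains at most $27\,|\chi(X)|$ torsion points.
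\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and context}
Let $A$ be a simple complex abelian variety of dimension $g$, let $X\subsetneq A$ be a subvariety, and let $\Gamma\subset A(\CC)$ be a subgroup of finite rank $\rho$. The Mordell--Lang theorem says that $X\cap\Gamma$ is finite. The case of the torsion subgroup, where $\rho=0$, is the Manin--Mumford theorem. Following work on curves by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}, Gao--Ge--K\"uhne \cite{GGK} proved a uniform version: $X\cap\Gamma$ has at most $c(g,d)^{1+\rho}$ points, where $d$ is the degree of $X$ for a polarization. Their constant is not explicit.

For algebraic tori one knows which invariant governs the count. A curve in $(\CC^\times)^2$ whose Newton polygon has area $v$ has at most $22v$ isolated torsion points \cite{BS}. Conjectures of Ruppert and Aliev--Smyth, proved by Mart\'inez \cite{Mar}, bound the number of isolated torsion points of a hypersurface linearly in the volume of its Newton polytope. Up to sign and normalization, that volume is the Euler characteristic of the general hypersurface with this polytope. This raises the corresponding question for abelian varieties: is the size of $X\cap\Gamma$ bounded linearly in the Euler characteristic of $X$, uniformly in $A$ and in every codimension?

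We answer this question for abelian varieties that have enough moduli. To allow singularities we use the \emph{Gauss degree} $\delta(X)$, the number of zeros of a general invariant one-form on the smooth locus of $X$; see \cite{FK}. If $X$ is smooth of dimension $k$, then
\[
\delta(X)=\int_X c_k(\Omega^1_X)=(-1)^k\chi(X).
\]
If $X$ is a curve of geometric genus $h$, then $\delta(X)\leq 2h-2$, whatever its degree.

Write $m(A)$ for the \emph{number of moduli} of $A$, the least transcendence degree over $\QQ$ of a field of definition. We call $A$ \emph{Hodge generic} if its Mumford--Tate group is $\GSp_{2g}$. A very general polarized abelian variety of any type is Hodge generic with $m(A)=g(g+1)/2$. The Jacobian of a very general curve of genus $g\geq2$ is Hodge generic with $m(A)=3g-3$.

\subsection{Outline of the paper}
We first state the results, and then describe the two ingredients of the proof.

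\subsubsection{Groups of finite rank}
The first bound applies as long as the number of moduli exceeds the rank by at least $2g$.

\begin{theorem}[see Theorem~\ref{thm:rank}]\label{intro:rank}
Let $A$ be a Hodge generic complex abelian variety of dimension $g$, and let $\Gamma\subset A(\CC)$ be a subgroup of rank $\rho\leq m(A)-2g$. Then every subvariety $X\subset A$ of dimension $0<k<g$ satisfies
\[
\sum_{x\in X\cap\Gamma}\mult_xX\ \leq\ \frac{(g+\rho+1)^k}{\binom{g-1}{k}}\;\delta(X).
\]
\end{theorem}

For very general $A$ this allows every rank up to $g(g-3)/2$. The proof does not use the Mordell--Lang theorem.

\subsubsection{Torsion points}
For torsion points on a very general abelian variety, the factor $g+1$ can be replaced by a number that tends to $1$. For $g\geq3$ put
\begin{equation}\label{eq:rg}
c_g:=\max\Big\{c\in\ZZ_{\geq 0}\ \Big|\ \frac{c(c+1)}{2}\leq g-1\Big\},\qquad r_g:=g-1-c_g .
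\end{equation}
Then $r_g\geq1$ and $r_g\geq g-1-\sqrt{2g}$.

\begin{theorem}[see Theorem~\ref{thm:torsion}]\label{intro:torsion}
Let $A$ be a complex abelian variety of dimension $g\geq3$ with $m(A)=g(g+1)/2$. Then every subvariety $X\subset A$ of dimension $0<k<g$ satisfies
\[
\sum_{x\in X\cap A_{\tors}}\mult_xX\ \leq\ \Big(1+\frac{2}{r_g}\Big)^{k}\frac{\delta(X)}{\binom{g-1}{k}}\ \leq\ \frac{27\,\delta(X)}{\binom{g-1}{k}} .
\]
\end{theorem}

The linear dependence on $\delta(X)$ is optimal, and $27$ cannot be replaced by a number smaller than $5$ (Example~\ref{ex:theta}). In \S\ref{sec:curves} we spell out the consequences for curves and their symmetric powers.

\subsubsection{Infinitesimal invariants}
In \S\ref{sec:moduli} we view $A$ as the geometric generic fibre of a family over a base of dimension $m(A)$. A point $x\in A$ then becomes a section. Differentiating this section, and pairing with an invariant one-form $\omega$, gives a covector on the base. It is well defined up to a Kodaira--Spencer term, and additive in $x$.

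In \S\ref{sec:nondeg} we show that these covectors are non-degenerate for \emph{every} $\omega\neq0$. Independent points give independent covectors (Proposition~\ref{prop:independent}). When the base is the whole moduli space, the covector is a quadratic form, and it has rank at least $r_g$ unless $x$ is torsion (Proposition~\ref{prop:corank}).

\subsubsection{Conormal varieties}
The covector depends on the derivative of $x$, so it is not an algebraic function of $(x,\omega)$. It becomes one when $x$ lies on $X$ and $\omega$ is conormal to $X$ at $x$, as we show in \S\ref{sec:conormal}. Determinants in these covectors then give sections of line bundles on the conormal variety, which vanish over $X\cap\Gamma$. By \S\ref{sec:nondeg} they have so few common zeros that a certain divisor class is nef. Its top self-intersection is therefore non-negative, and this inequality yields both theorems in \S\ref{sec:proof}.

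\subsection{Related work and future aspects}
Explicit bounds over function fields were obtained by differential-algebraic methods by Buium \cite{Bu}, Hrushovski--Pillay \cite{HP} and Binyamini \cite{Bi}. In higher dimension these are expressed through projective degrees. Galateau--Mart\'inez \cite{GM} bound torsion in terms of the degrees of equations for $X$, with a constant that depends on $A$. For a non-isotrivial curve in its Jacobian, Looper--Silberman--Wilms \cite{LSW} bound the number of torsion points by a quadratic polynomial in the genus.

Theorem~\ref{intro:rank} is closer in shape to Coleman's effective form of Chabauty's method \cite{Co85}, which also gives a small bound under a hypothesis on the rank. Uniform versions of that method, for curves with $\rho\leq g-3$, are due to Stoll \cite{St} and Katz--Rabinoff--Zureick-Brown \cite{KRZ}. A version for surfaces with $\rho\leq1$ is due to Caro--Pasten \cite{CP}.

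Several ideas in the proof come from earlier work. The derivative of a section goes back to Manin, see \cite{Co90}, and our covector is the infinitesimal invariant of its normal function in the sense of Griffiths. Voisin \cite{Vo} has recently used such invariants to study the Chow ring of a very general abelian variety. Lemma~\ref{lem:maxrank} is a case of the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN}, and we follow their argument. Its use to compute ranks parallels the work of Andr\'e--Corvaja--Zannier \cite{ACZ} and Gao \cite{Ga} on the Betti map. Lemma~\ref{lem:vanishing} is the generic regularity condition of Verdier \cite{Ve}. Deriving intersection inequalities from a deformation that preserves multiplicities is the method of Ein--Lazarsfeld \cite{EL} and Xu \cite{Xu}.

We do not answer the question for all abelian varieties. The argument needs many independent derivations. It gives nothing when $m(A)<2g+\rho$, and in particular nothing for abelian varieties defined over $\Qbar$.

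\medskip
\noindent\textbf{Conventions.}
Varieties are reduced and irreducible, and subvarieties are closed. The rank of an abelian group $\Gamma$ is $\dim_\QQ\Gamma\otimes\QQ$. Points of an abelian variety are \emph{independent} if they are linearly independent over $\ZZ$. We write $\PP(W)$ for the space of lines in $W$, and $\chi$ for the topological Euler characteristic.

\section{Abelian Varieties with Many Moduli}\label{sec:moduli}

\subsection{Passing to the generic fibre}\label{subsec:generic}
Let $A$ be as in Theorem~\ref{intro:rank} or Theorem~\ref{intro:torsion}, and put $m=m(A)$. Choose a polarization and a level structure. Then $A$ defines a complex point of a fine moduli scheme over $\Qbar$. Let $S_0$ be the smallest $\Qbar$-subvariety containing this point; it has dimension $m$. Let $S$ be the smooth locus of $S_0\otimes\CC$, and let $K$ be an algebraic closure of $\CC(S)$.

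The moduli point of $A$ gives an embedding $\Qbar(S_0)\subset\CC$. Both $\CC$ and $K$ are algebraically closed, and their transcendence degree over $\Qbar(S_0)$ is the cardinality of the continuum. They are therefore isomorphic over $\Qbar(S_0)$. Such an isomorphism identifies $A$ with the geometric generic fibre of the universal family over $S$. It preserves dimensions, multiplicities, Gauss degrees and ranks of subgroups. \emph{From now on $A$ denotes this abelian variety over $K$.}

The Mumford--Tate group of a very general fibre over $S$ is $\GSp_{2g}$. In Theorem~\ref{intro:rank} this holds because one fibre has this group. In Theorem~\ref{intro:torsion} it holds because $S$ is a component of the moduli space.

\begin{definition}
A \emph{model} is a smooth complex variety $U$ with an \'etale map $U\to S$ and an embedding $\CC(U)\subset K$ over $\CC(S)$. We write $\cA\to U$ for the pull-back of the universal family.
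\end{definition}

Any finite collection of varieties, morphisms and points over $K$ spreads out over some model. We replace $U$ by a dense open subset or by an \'etale cover without further comment, and we use the same letter for a $K$-point and for the corresponding section. The tangent bundle of $U$ has generic fibre
\[
T:=\Der(K/\CC),
\]
a $K$-vector space of dimension $m$.

\subsection{The logarithmic derivative of a point}
Let $\cH$ be the bundle of first de Rham homology groups of $\cA\to U$, with its Gauss--Manin connection $\nabla$. The polarization gives a flat symplectic form $\langle\ ,\ \rangle$ on $\cH$. The Hodge filtration is a Lagrangian subbundle $\cW\subset\cH$, and $\cH/\cW$ is the Lie algebra of $\cA$. We identify $\omega\in\cW$ with the invariant one-form $\langle\omega,\cdot\,\rangle$. Write $W$ for the fibre of $\cW$ over $K$.

Since $\cW$ is isotropic, the \emph{Kodaira--Spencer pairing}
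\[
\kappa\colon W\times W\longrightarrow T^*,\qquad \kappa(\omega,u):=\langle\omega,\nabla u\rangle ,
\]
is $K$-bilinear and symmetric. If $m=g(g+1)/2$, then $U$ is \'etale over the moduli space, and $\kappa$ induces an isomorphism $\Sym^2W\cong T^*$.

Let $\cA^\natural\to\cA$ be the universal vector extension. Its kernel is $\cW$, and it has local sections in the Zariski topology. Analytically, $\cA^\natural$ is the quotient of $\cH$ by the integral homology lattice. The flat sections of $\cH$ therefore define a foliation of $\cA^\natural$ transverse to the fibres over $U$. We use the standard fact that this foliation is algebraic, see \cite{MM} and \cite[Appendix]{BP}.

For a point $\tilde x\in\cA^\natural$ above $x\in\cA$ and $s\in U$, let
\[
h_{\tilde x}\colon T_sU\longrightarrow T_x\cA
\]
be the lift to the leaf through $\tilde x$, followed by the projection to $\cA$.

A section $\tilde x$ of $\cA^\natural$ has a local holomorphic logarithm $\nu$, which is a section of $\cH$ determined up to a lattice vector. The $\cH$-valued one-form
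\[
\ell(\tilde x):=\nabla\nu
\]
is the difference between $d\tilde x$ and the lift to the leaves, so it is algebraic. It is additive in $\tilde x$, and $\ell(u)=\nabla u$ for a section $u$ of $\cW$. If $x$ is the image of $\tilde x$ in $\cA$, then
\begin{equation}\label{eq:dx}
dx=h_{\tilde x}+\big(\ell(\tilde x)\bmod\cW\big),\qquad
h_{\tilde x+u}=h_{\tilde x}-\big(\nabla u\bmod\cW\big).
\end{equation}
The second identity follows by applying the first to $\tilde x$ and to $\tilde x+u$.

\begin{definition}
For $\tilde x\in A^\natural(K)$ and $\omega\in W$, the \emph{infinitesimal invariant} is
\[
\alpha(\tilde x,\omega):=\langle\omega,\ell(\tilde x)\rangle\in T^* .
\]
\end{definition}

It is additive in $\tilde x$ and $K$-linear in $\omega$. For $u\in W$ we have
\begin{equation}\label{eq:alpha}
\alpha(\tilde x+u,\omega)=\alpha(\tilde x,\omega)+\kappa(\omega,u).
\end{equation}
Since $W$ is divisible, a torsion point of $A$ has a torsion lift $\tilde x$. For this lift $\alpha(\tilde x,\omega)=0$.

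\subsection{Monodromy}\label{subsec:monodromy}
Fix independent points $y_1,\dots,y_t\in A(K)$, lifts $\tilde y_j\in A^\natural(K)$, and local logarithms $\nu_j$ of the lifts. Let $H=\CC^{2g}$ with its standard symplectic form.

\begin{construction}\label{constr:P}
Give the bundle $\cN:=\cH\oplus\cO_U^{\,t}$ the algebraic connection
\[
\nabla(w,b_1,\dots,b_t):=\Big(\nabla w+\sum_jb_j\,\ell(\tilde y_j),\ db_1,\dots,db_t\Big).
\]
It is flat. Its local flat sections are $(w_0-\sum_j b_j\nu_j,\,b)$, with $w_0$ flat and $b$ constant.

Let $P\to U$ be the bundle of isomorphisms $H\oplus\CC^t\to\cN_s$ that restrict to a symplectic isomorphism $H\to\cH_s$ and induce the identity on the quotient $\CC^t$. This is an algebraic principal bundle, with a flat algebraic connection, under the connected group
\[
G:=\Sp(H)\ltimes H^t .
\]
\end{construction}

Call $s\in U$ \emph{general} if $\cA_s$ is Hodge generic and the points $y_j(s)$ are independent. The points that are not general lie in a countable union of proper closed analytic subsets of $U$.

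\begin{lemma}\label{lem:monodromy}
Let $D\subset U$ be a subvariety of positive dimension that contains a general point, and let $D^\circ$ be a smooth dense Zariski open subset of $D$. Then the monodromy group of $P$ over $D^\circ$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
Let $G'\subset G$ be the Zariski closure of the monodromy group. In a flat frame coming from rational homology, $G'$ is defined over $\QQ$.

By Andr\'e's theorem \cite[Theorem~1]{An}, the connected algebraic monodromy group of $\cH$ over $D^\circ$ is a normal subgroup of the derived group of the generic Mumford--Tate group. Here that derived group is $\Sp(H)$. The monodromy is infinite, since otherwise the theorem of the fixed part would make the moduli map constant on $D$. As $\Sp(H)$ is almost simple, $G'$ surjects onto it.

The kernel $G'\cap H^t$ is thus an $\Sp(H)$-stable subspace defined over $\QQ$. It has the form $H\otimes L$ for a rational subspace $L\subset\CC^t$. Suppose that $L\neq\CC^t$. Choose a non-zero $(n_j)\in\ZZ^t$ that annihilates $L$, and put $y=\sum n_jy_j$. The image of $G'$ in the corresponding quotient $\Sp(H)\ltimes H$ of $G$ is isomorphic to $\Sp(H)$. It is reductive and defined over $\QQ$, so its affine action on $H$ has a rational fixed point. Hence some multiple $Ny$, with $N\geq1$, has a single-valued logarithm $\nu$ on $D^\circ$.

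For each $n\geq1$, the exponential of $\nu/n$ is a section of the finite \'etale cover $[n]^{-1}(Ny)\to D^\circ$, and so it is algebraic. Thus $Ny$ is divisible by every $n$ in $\cA(\CC(D))$. The family over $D^\circ$ has no constant part, so this group is finitely generated by the Lang--N\'eron theorem. Therefore $Ny=0$ on $D$, which is impossible at a general point.
\end{proof}

\section{Non-degeneracy of Infinitesimal Invariants}\label{sec:nondeg}

\subsection{A maximal rank lemma}
We keep the notation of \S\ref{subsec:monodromy}. Let $O$ be an orbit of $G$ in an algebraic representation, and let $Z\to U$ be a smooth morphism from a variety. Write $P_Z$ for the pull-back of $P$, and let $v$ be an algebraic section of the associated bundle $P_Z\times^GO$. In a local flat frame, $v$ is a holomorphic map $\Psi$ from an open subset of $Z$ to $O$. Its rank does not depend on the frame. Since the connection is algebraic, the rank is constant on a dense Zariski open subset of $Z$.

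\begin{lemma}[cf.\ \cite{BCFN}]\label{lem:maxrank}
Suppose that $\Psi$ restricts to an immersion on the fibres of $Z\to U$. Then the generic rank of $\Psi$ is $\min(\dim Z,\dim O)$.
\end{lemma}

\begin{proof}
Shrink $Z$ so that the rank is constant, and suppose that it is smaller than both dimensions. Let $\fg$ be the Lie algebra of $G$, and let $\Omega$ be the connection form, an algebraic $\fg$-valued one-form on $P_Z$. A flat frame identifies $P_Z$ locally with $Z\times G$. In this identification, $\Omega$ is the pull-back of the Maurer--Cartan form of $G$.

Fix $o\in O$, and let $P_o\subset P_Z$ be the smooth closed algebraic subset of frames in which $v$ equals $o$. Locally
\[
P_o=\{(z,\sigma)\in Z\times G\mid\Psi(z)=\sigma\cdot o\}.
\]
The rank of $\Psi$ is less than $\dim O$. So the projection of $P_o$ to $G$ lies locally in a submanifold of positive codimension, and
\begin{equation}\label{eq:proper}
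\Omega(T_pP_o)\neq\fg\qquad\text{for all }p\in P_o .
\end{equation}

Choose $p\in P_o$ above a general point of $U$. Let $F$ be a small connected neighbourhood of $p$ in the intersection of $P_o$ with the horizontal leaf through $p$. It is isomorphic to an open subset of a fibre of $\Psi$, so it is a manifold of positive dimension. Let $B\subset P_o$ be its Zariski closure. Then $B$ is irreducible, and every non-empty open subset of $F$ is Zariski dense in $B$.

Let $B^\circ\subset B$ be a smooth dense Zariski open subset on which $\Omega$ has constant rank. The local projections $B^\circ\to G$ have constant rank, so the images of their differentials are locally constant along their fibres. Hence the algebraic map $b\mapsto\Omega(T_bB^\circ)$, with values in a Grassmannian of $\fg$, is locally constant on $F\cap B^\circ$. By density it is constant on $B^\circ$. Call its value $\fs$. By \eqref{eq:proper} we have $\fs\neq\fg$. The equation $d\Omega+\frac12[\Omega,\Omega]=0$ shows that $\fs$ is a Lie subalgebra.

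The pull-back of $P$ to $B^\circ$ has a tautological section, and its connection form in this section is $\Omega|_{B^\circ}$. So the monodromy over $B^\circ$ lies in the connected Lie subgroup of $G$ with Lie algebra $\fs$.

Now let $D\subset U$ be the Zariski closure of the image of $B$. It contains a general point. It has positive dimension, because $\Psi$ is an immersion on the fibres of $Z\to U$. After shrinking, $B^\circ$ maps dominantly to a smooth open subset $D^\circ$, and the image of $\pi_1(B^\circ)$ in $\pi_1(D^\circ)$ has finite index. By Lemma~\ref{lem:monodromy}, the monodromy over $B^\circ$ is Zariski dense in $G$. It normalizes $\fs$, so $\fs$ is an ideal of $\fg$.

An ideal with non-zero image in the simple algebra $\mathfrak{sp}(H)$ surjects onto it. It then contains $[\mathfrak{sp}(H),H^t]=H^t$, and so it equals $\fg$. Therefore $\fs\subset H^t$. The monodromy over $B^\circ$ then lies in $H^t$, which contradicts its density.
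\end{proof}

\subsection{Independent points}
Fix a basis $w_1,\dots,w_g$ of $W$.

\begin{proposition}\label{prop:independent}
Let $y_1,\dots,y_t\in A(K)$ be independent, with lifts $\tilde y_j$, and suppose that $t\leq m-2g+1$. Then for every non-zero $\omega\in W$ the $g+t$ covectors
\[
\kappa(\omega,w_1),\dots,\kappa(\omega,w_g),\quad\alpha(\tilde y_1,\omega),\dots,\alpha(\tilde y_t,\omega)
\]
are linearly independent in $T^*$.
\end{proposition}

\begin{proof}
Choose a model on which $\omega$ vanishes nowhere. The linear forms on $H\oplus\CC^t$ with non-zero restriction to $H$ form a single $G$-orbit $O$, of dimension $2g+t$. Put $Z=U\times\CC^\times$, with coordinate $\lambda$ on the second factor. Let $v$ be the linear form $(w,b)\mapsto\lambda\langle\omega,w\rangle$ on $\cN$. In a flat frame it is given, up to signs, by
\[
\Psi=\big(\lambda\omega,\ \lambda\langle\omega,\nu_1\rangle,\dots,\lambda\langle\omega,\nu_t\rangle\big)\in H\oplus\CC^t .
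\]
This is an immersion on the fibres of $Z\to U$, and $\dim Z=m+1\geq2g+t$. By Lemma~\ref{lem:maxrank}, $\Psi$ is generically a submersion.

The differential of $\Psi$ sends a tangent vector $(\xi,\dot\lambda)$ to
\[
\Big(w,\ \big(\langle w,\nu_j\rangle+\lambda\langle\omega,\nabla_\xi\nu_j\rangle\big)_j\Big),\qquad\text{where } w=\dot\lambda\,\omega+\lambda\nabla_\xi\omega .
\]
Subtract $\langle w,\nu_j\rangle$ from the $j$-th scalar coordinate, and then reduce $w$ modulo $\cW$. We find that
\[
\xi\longmapsto\big(\nabla_\xi\omega\bmod\cW,\ (\langle\omega,\nabla_\xi\nu_j\rangle)_j\big)
\]
is generically surjective onto $\cH/\cW\oplus\CC^t$. In the coordinates $\langle w_i,\cdot\,\rangle$ on $\cH/\cW$, the components of this map are the covectors in the statement.
\end{proof}

\subsection{The rank of a single invariant}
In this subsection $g\geq3$ and $m=g(g+1)/2$. We identify $T^*$ with $\Sym^2W$, so that $\kappa(\omega,u)=\omega\cdot u$. Let $\omega\neq0$. By \eqref{eq:alpha}, the image
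\[
\bar\alpha(x,\omega)\in\Sym^2(W/K\omega)
\]
of $\alpha(\tilde x,\omega)$ does not depend on the lift $\tilde x$. It is a quadratic form in $g-1$ variables.

Symmetric matrices of corank $c$ have codimension $c(c+1)/2$, while $[\omega]$ moves in a space of dimension $g-1$. A naive count therefore predicts that the corank never exceeds the number $c_g$ in \eqref{eq:rg}. We show that the prediction holds for every point of infinite order.

\begin{proposition}\label{prop:corank}
If $x\in A(K)$ is not torsion and $\omega\in W$ is non-zero, then $\bar\alpha(x,\omega)$ has rank at least $r_g$.
\end{proposition}

\begin{proof}
Let $e$ be the rank, and put $c=g-1-e$. Diagonalize $\bar\alpha(x,\omega)$ over $K$, and adjust the lift $\tilde x$ using \eqref{eq:alpha}. We may then assume that
\begin{equation}\label{eq:squares}
\alpha(\tilde x,\omega)=\omega_1^2+\dots+\omega_e^2 ,
\end{equation}
where $\omega,\omega_1,\dots,\omega_e\in W$ are linearly independent. Choose a model on which they are independent at every point. We apply Construction~\ref{constr:P} with $t=1$ and $\tilde y_1=\tilde x$. Let $\nu$ be a local logarithm of $\tilde x$.

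The presentation \eqref{eq:squares} is not unique, and we add its ambiguity to the parameter space. Put
\[
Z:=U\times\CC^\times\times\SO_e(\CC)\times\CC^e ,
\]
with coordinates $\lambda$, $R$, $b$ on the last three factors. Define sections of the pull-back of $\cW$ to $Z$ by
\[
\eta_i=\sum_jR_{ij}\omega_j,\qquad
\omega'=\lambda^2\omega,\qquad
\omega_i'=\lambda(\eta_i+b_i\omega),\qquad
u=\sum_i(2b_i\eta_i+b_i^2\omega).
\]
For any two sections $a,a'$ of this pull-back, $\langle a,\nabla a'\rangle$ is the one-form on $Z$ given by $a\cdot a'\in\Sym^2\cW=\Omega^1_U$. Indeed, derivatives in the new directions stay in the isotropic bundle $\cW$. Since $\sum\eta_i^2=\sum\omega_i^2$, equation \eqref{eq:squares} gives an identity of one-forms on $Z$:
\begin{equation}\label{eq:oneform}
\langle\omega',\nabla(\nu+u)\rangle
=\lambda^2\Big(\sum_i\eta_i^2+\omega\cdot u\Big)
=\sum_i(\omega_i')^2
=\sum_i\langle\omega_i',\nabla\omega_i'\rangle .
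\end{equation}

Let $v$ be the algebraic section $\big(\omega',\omega_1',\dots,\omega_e',(u,1)\big)$ of $\cH^{e+1}\oplus\cN$ over $Z$. In a flat frame it is the map
\[
\Psi=(\omega',\omega_1',\dots,\omega_e',\nu+u)\in H^{e+2} .
\]
It takes values in the set $O$ of tuples $(a,a_1,\dots,a_e,n)$ in which $a,a_1,\dots,a_e$ are a basis of an isotropic subspace and $n$ is arbitrary. By Witt's theorem, $O$ is a single orbit of $G=\Sp(H)\ltimes H$. The map $\Psi$ is an immersion on the fibres of $Z\to U$, because $\omega'$ and the $\omega_i'$ locally determine $\lambda$, $R$ and $b$ holomorphically.

Consider the one-form
\[
\vartheta:=\langle a,dn\rangle-\sum_i\langle a_i,da_i\rangle
\]
on $H^{e+2}$. Equation \eqref{eq:oneform} says that $\Psi^*\vartheta=0$. The restriction of $\vartheta$ to $O$ vanishes nowhere, since $a\neq0$ and $n$ is arbitrary. So $\Psi$ is nowhere a submersion onto $O$. By Lemma~\ref{lem:maxrank}, its generic rank is $\dim Z$.

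The two-form $d\vartheta$ is symplectic on $H^{e+2}$, and $\Psi^*d\vartheta=0$. Hence $\dim Z$ is at most half the dimension of $H^{e+2}$, that is,
\[
\frac{g(g+1)}2+1+\frac{e(e+1)}2\ \leq\ g(e+2).
\]
Substituting $e=g-1-c$ turns this into $c(c+1)/2\leq g-1$. Thus $c\leq c_g$ and $e\geq r_g$.
\end{proof}

\section{The Conormal Variety of a Family}\label{sec:conormal}

Throughout this section $X\subset A$ is a subvariety over $K$ of dimension $0<k<g$, and $\Sigma\subset X(K)$ is a finite set.

\subsection{Resolving the conormal variety}
We use covectors on the total space $\cA$, so that they record how $X$ moves. For a covector $\theta\in T^*\cA$, let $\omega(\theta)\in\cW$ be its restriction to the fibre of $\cA\to U$.

\begin{construction}\label{constr:Y}
Spread $X$ out to a subvariety $\cX\subset\cA$. In $\PP(T^*\cA)$, take the closure of the set of conormal lines at smooth points of $\cX$. Let $\Lambda$ be the fibre of this closure over $K$. Over the smooth locus of $X$, the map $\theta\mapsto\omega(\theta)$ identifies $\Lambda$ with the projectivized conormal bundle of $X$ in $A$. In particular, $\Lambda$ is a projective variety of dimension $g-1$.

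Choose a projective resolution $Y\to\Lambda$, and write $\pi\colon Y\to A$ for the projection. We require that the ideal of each $x\in\Sigma$ pulls back to an invertible ideal $\cO_Y(-E_x)$, and that
\[
E:=\sum_{x\in\Sigma}E_x
\]
has simple normal crossing support. Spread $Y$ out to a smooth family $\cY\to U$ in which the support of $E$ has relative normal crossings. Let $L^{-1}\subset\pi^*\Omega^1_\cA$ be the tautological line bundle.
\end{construction}

The composition $L^{-1}\to\pi^*\Omega^1_\cA\to\Omega^1_\cY$ vanishes over the smooth locus of $\cX$, and hence everywhere. Equivalently,
\begin{equation}\label{eq:legendre}
\theta(\pi_*\xi)=0\qquad\text{for every }\theta\in L^{-1}\text{ and every tangent vector }\xi\text{ to }\cY .
\end{equation}
A regular function on $T^*\cA$ that is homogeneous of degree $d$ along the fibres restricts to a section of $L^d$.

For $\theta\in T^*_x\cA$ and a lift $\tilde x$ of $x$, define a covector on $U$ by
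\[
\beta(\tilde x,\theta):=-\theta\circ h_{\tilde x} .
\]
Unlike $\alpha$, this is an algebraic function of its arguments. It is linear in $\theta$, and by \eqref{eq:dx}
\begin{equation}\label{eq:beta}
\beta(\tilde x+u,\theta)=\beta(\tilde x,\theta)+\kappa(\omega(\theta),u).
\end{equation}
Let $x\in A(K)$, and let $\theta$ be a $K$-point of $T^*\cA$ above $x$. We say that $\theta$ is \emph{conormal to the section} $x$ if $\theta\circ dx=0$. In that case \eqref{eq:dx} gives
\begin{equation}\label{eq:betaalpha}
\beta(\tilde x,\theta)=\alpha(\tilde x,\omega(\theta)).
\end{equation}

\begin{lemma}\label{lem:points}
Let $y\in Y(K)$, put $x=\pi(y)$, and let $\theta$ span $L^{-1}_y$. Then $\theta$ is conormal to the section $x$, and $\omega(\theta)\neq0$. Moreover, $L$ is globally generated on $Y$, and $L^{g-1}=\delta(X)$.
\end{lemma}

\begin{proof}
Regard $y$ as a section of $\cY\to U$. Applying \eqref{eq:legendre} to its tangent vectors gives $\theta\circ dx=0$. The section $x$ is transverse to the fibres, and $\theta\neq0$. So $\theta$ cannot also vanish on the fibre, that is, $\omega(\theta)\neq0$.

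It follows that $L^{-1}\to W\otimes\cO_Y$ is a subbundle. Hence $L$ is the pull-back of $\cO(1)$ under a morphism $Y\to\PP(W)$ between varieties of dimension $g-1$. The fibre over a general $[\omega]$ lies in the open set where $Y$ agrees with the projectivized conormal bundle. It consists of the zeros of $\omega$ on the smooth locus of $X$.
\end{proof}

\subsection{Vanishing along a section}
To count with multiplicities we need vanishing along $E_x$ as a divisor, and not only as a set.

\begin{lemma}\label{lem:vanishing}
Let $x\in\Sigma$. Let $f$ be a regular function on the part of $T^*\cA$ above a neighbourhood of the section $x$, homogeneous of degree $d$ along the fibres. If $f$ vanishes on the covectors conormal to the section $x$, then it defines a section of $L^d(-E_x)$ near $E_x$.
\end{lemma}

\begin{proof}
We work analytically near a point of $E_x$ in $\cY$. Choose coordinates $\tau_i$ on $U$. Extend them to coordinates $(\tau_i,z_j)$ on $\cA$ in which the section $x$ is $\{z=0\}$. Write a local generator of $L^{-1}$ as
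\[
\theta=\sum_ia_i\,d\tau_i+\sum_jb_j\,dz_j .
\]
The support of $E_x$ has relative normal crossings. So $\partial/\partial\tau_i$ lifts to a local vector field $\xi_i$ on $\cY$ that is tangent to each of its components. This vector field preserves the ideal $\cO(-E_x)$, which contains the $z_j$. By \eqref{eq:legendre},
\[
a_i=-\sum_jb_j\,\xi_i(z_j)\in\cO(-E_x).
\]
The conormal bundle of the section is the submanifold $\{z=0,\ a=0\}$ of $T^*\cA$. Hence $f$ lies in the ideal generated by the $z_j$ and the $a_i$, and the lemma follows.
\end{proof}

\subsection{From sections to counts}
The next proposition reduces both theorems to the construction of a suitable section.

\begin{proposition}\label{prop:count}
Let $p,q\geq1$ be integers, and let $V$ be a finite-dimensional $K$-vector space. Suppose that $\Phi$ is a section of $V\otimes L^p(-qE)$ on $Y$ whose zeros all lie above a countable subset of $A(K)$. Then
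\[
\sum_{x\in\Sigma}\mult_xX\ \leq\ \Big(\frac pq\Big)^k\frac{\delta(X)}{\binom{g-1}{k}} .
\]
\end{proposition}

\begin{proof}
Put $a=p/q$. We first show that $aL-E$ is nef. Let $C\subset Y$ be a curve. If $\pi(C)$ is a curve, then it has uncountably many $K$-points. So $\Phi$ does not vanish identically on $C$, and $(pL-qE)\cdot C\geq0$. If $\pi(C)$ is a point, then $\cO_Y(-E)$ is generated near $C$ by functions pulled back from $A$, so $-E\cdot C\geq0$. Also $L\cdot C\geq0$ by Lemma~\ref{lem:points}. This proves nefness, and Kleiman's theorem gives $(aL-E)^{g-1}\geq0$.

For $x\in\Sigma$ and $1\leq j\leq g-1$ put
\[
e_{x,j}:=L^{g-1-j}\cdot(-E_x)^{j-1}\cdot E_x .
\]
Both $L$ and $-E_x$ are nef on every component of $E_x$, so $e_{x,j}\geq0$. The divisors $E_x$ are pairwise disjoint. Expanding, and keeping only the terms with $j=k$, we obtain
\begin{align*}
0\leq(aL-E)^{g-1}&=a^{g-1}\delta(X)-\sum_{j=1}^{g-1}\binom{g-1}{j}a^{g-1-j}\sum_{x\in\Sigma}e_{x,j}\\
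&\leq a^{g-1}\delta(X)-\binom{g-1}{k}a^{g-1-k}\sum_{x\in\Sigma}e_{x,k}.
\end{align*}

It remains to show that $e_{x,k}=\mult_xX$. The morphism $\pi$ factors through the blow-up $X'$ of $X$ at $x$, and $E_x$ is the pull-back of the exceptional divisor $E'$. The general fibre of $Y\to X'$ is birational to a linear subspace $\PP^{g-1-k}\subset\PP(W)$, with $L$ the pull-back of $\cO(1)$. So the $k$-cycle $L^{g-1-k}\cap[Y]$ pushes forward to $[X']$. By the projection formula,
\[
e_{x,k}=(-E')^{k-1}\cdot E' .
\]
The right-hand side is $\mult_xX$, by \cite[\S4.3]{Fu}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Set-up}
By \S\ref{subsec:generic} we may work over $K$. Let $\Gamma\subset A(K)$ be a subgroup of finite rank. We replace it by its division hull
\[
\{x\in A(K)\mid Nx\in\Gamma\text{ for some }N\geq1\},
\]
which is countable and has the same rank. It suffices to bound the sum of the multiplicities over an arbitrary finite subset $\Sigma\subset X\cap\Gamma$. Fix such a subset, and let $Y$, $L$ and $E$ be as in Construction~\ref{constr:Y}.

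\subsection{Groups of finite rank}

\begin{theorem}\label{thm:rank}
Let $A$ be a Hodge generic complex abelian variety of dimension $g$, and let $\Gamma\subset A(\CC)$ have rank $\rho\leq m(A)-2g$. For every subvariety $X\subset A$ of dimension $0<k<g$,
\[
\sum_{x\in X\cap\Gamma}\mult_xX\ \leq\ \frac{(g+\rho+1)^k}{\binom{g-1}{k}}\;\delta(X).
\]
\end{theorem}

\begin{proof}
Choose independent points $y_1,\dots,y_\rho\in\Gamma$ and lifts $\tilde y_j$. For a covector $\theta$ at a point $x$, write $\omega=\omega(\theta)$ and put
\[
\Phi(\theta):=\kappa(\omega,w_1)\wedge\dots\wedge\kappa(\omega,w_g)\wedge
\alpha(\tilde y_1,\omega)\wedge\dots\wedge\alpha(\tilde y_\rho,\omega)\wedge\beta(\tilde x,\theta).
\]
This lies in $\bigwedge^{g+\rho+1}T^*$. By \eqref{eq:beta} it does not depend on the lift $\tilde x$. The points $\tilde y_j$ are fixed, so every factor is an algebraic function that is linear in $\theta$. Since $A^\natural\to A$ has Zariski local sections, $\Phi$ is a regular function on the fibre of $T^*\cA$ over $K$, homogeneous of degree $g+\rho+1$.

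Suppose that $\theta$ is conormal to the section $x$. By \eqref{eq:betaalpha}, the last factor of $\Phi(\theta)$ is then $\alpha(\tilde x,\omega)$.

If $x\in\Gamma$, then $N\tilde x=\sum n_j\tilde y_j+u$ for some $N\geq1$, integers $n_j$, and $u\in W$. By additivity and \eqref{eq:alpha}, the last factor is a linear combination of the others, so $\Phi(\theta)=0$. By Lemma~\ref{lem:vanishing}, $\Phi$ defines a section of $\bigwedge^{g+\rho+1}T^*\otimes L^{g+\rho+1}(-E)$.

If $x\notin\Gamma$, then $y_1,\dots,y_\rho,x$ are independent, and $\rho+1\leq m-2g+1$. By Proposition~\ref{prop:independent}, $\Phi(\theta)\neq0$ provided that $\omega\neq0$. By Lemma~\ref{lem:points}, this applies at every $K$-point of $Y$ above $x$.

Thus all zeros of the section lie above the countable set $\Gamma$. Proposition~\ref{prop:count}, with $p=g+\rho+1$ and $q=1$, completes the proof.
\end{proof}

\subsection{Torsion points}

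\begin{theorem}\label{thm:torsion}
Let $A$ be a complex abelian variety of dimension $g\geq3$ with $m(A)=g(g+1)/2$. For every subvariety $X\subset A$ of dimension $0<k<g$,
\[
\sum_{x\in X\cap A_{\tors}}\mult_xX\ \leq\ \Big(1+\frac{2}{r_g}\Big)^{k}\frac{\delta(X)}{\binom{g-1}{k}} .
\]
Moreover, $(1+2/r_g)^{g-1}\leq27$.
\end{theorem}

\begin{proof}
Take $\Gamma=A_{\tors}$ and put $r=r_g$. View $T^*=\Sym^2W$ as the space of symmetric tensors in $W\otimes W$. We compute in the commutative algebra
\[
\bigoplus_i\ \textstyle\bigwedge^iW\otimes\bigwedge^iW ,
\]
whose product is the wedge product in each factor. For a covector $\theta$ at a point $x$, write $\omega=\omega(\theta)$ and put
\[
\Phi(\theta):=\beta(\tilde x,\theta)^r\cdot(\omega\otimes\omega)\ \in\ \textstyle\bigwedge^{r+1}W\otimes\bigwedge^{r+1}W .
\]
By \eqref{eq:beta}, changing the lift adds a multiple of $\omega\otimes u+u\otimes\omega$ to $\beta$. This tensor is annihilated by $\omega\otimes\omega$. So $\Phi$ is a regular function on the fibre of $T^*\cA$ over $K$, homogeneous of degree $r+2$.

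Let $x\in\Sigma$. Choose a section of $A^\natural\to A$ near $x$ whose value at $x$ is a torsion lift, and use it to compute $\beta$. By \eqref{eq:betaalpha}, all entries of $\beta$ then vanish on the covectors conormal to the section $x$. By Lemma~\ref{lem:vanishing} they are local sections of $L(-E_x)$. Since $\Phi$ has degree $r$ in these entries, it defines a vector-valued section of $L^{r+2}(-rE)$.

Now let $y\in Y(K)$ lie above a point $x$ of infinite order, and let $\theta$ span $L_y^{-1}$. By Lemma~\ref{lem:points} and \eqref{eq:betaalpha}, we have $\omega\neq0$ and $\beta(\tilde x,\theta)=\alpha(\tilde x,\omega)$. Wedging with $\omega$ embeds $\bigwedge^r(W/K\omega)$ in $\bigwedge^{r+1}W$. Hence $\Phi(\theta)=0$ if and only if all $r\times r$ minors of $\bar\alpha(x,\omega)$ vanish. Proposition~\ref{prop:corank} excludes this. The first inequality now follows from Proposition~\ref{prop:count}, with $p=r+2$ and $q=r$.

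For the second inequality, write $c=c_g\geq 1$, so that $g-1=r+c$. By \eqref{eq:rg} we have $r\geq\max(1,c(c-1)/2)$. If $c\geq5$, then $r\geq2c$, and
\[
(1+2/r)^{r+c}\leq\exp(2+2c/r)\leq\exp(3)<27 .
\]
For fixed $c\geq1$ the function $r\mapsto(r+c)\log(1+2/r)$ is decreasing, because
\[
\log\Big(1+\frac2r\Big)\leq\frac1r+\frac1{r+2}\leq\frac{2(r+c)}{r(r+2)} .
\]
For $c=1,2,3,4$ it is therefore enough to take $r=1,1,3,6$ respectively. The resulting values are $3^2$, $3^3$, $(5/3)^6$ and $(4/3)^{10}$, and none of them exceeds $27$.
\end{proof}

\begin{example}\label{ex:theta}
Let $\Theta$ be a symmetric theta divisor on a very general principally polarized abelian fourfold. It is smooth, and $\delta(\Theta)=\Theta^4=24$. It contains the $120$ odd two-torsion points. For $n\geq1$, the divisor $X_n=[n]^{-1}\Theta$ is smooth and connected, with $\delta(X_n)=24n^8$. It contains at least $120n^8=5\,\delta(X_n)$ torsion points. So no bound of smaller order than $\delta(X)$ can hold, and the best absolute constant in Theorem~\ref{intro:torsion} lies between $5$ and $27$.
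\end{example}

\section{Curves and Their Symmetric Powers}\label{sec:curves}

For curves, Theorem~\ref{thm:torsion} bounds the canonical degree on a blow-up of $A$ by the genus. This is an inequality of the kind that Vojta's conjecture predicts. It has no error term involving the degree, and it is uniform in the set of points blown up.

\begin{corollary}
Let $A$ be a very general polarized abelian variety of dimension $g\geq3$, and let $C\subset A$ be a curve of geometric genus $h$. Then
\[
\sum_{x\in C\cap A_{\tors}}\mult_xC\ \leq\ \Big(1+\frac2{r_g}\Big)\frac{2h-2}{g-1}.
\]
Equivalently, if $\widetilde A$ is the blow-up of $A$ at any finite set of torsion points, then the strict transform $\widetilde C$ satisfies
\[
K_{\widetilde A}\cdot\widetilde C\ \leq\ \Big(1+\frac2{r_g}\Big)(2h-2).
\]
\end{corollary}

\begin{proof}
A general invariant one-form pulls back to a non-zero one-form on the normalization of $C$, so $\delta(C)\leq2h-2$. Apply Theorem~\ref{thm:torsion} with $k=1$. For the second form, note that $K_{\widetilde A}$ is $g-1$ times the exceptional divisor.
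\end{proof}

For Jacobians, the hypothesis of Theorem~\ref{thm:rank} becomes $\rho\leq g-3$. This is the same range of ranks as in \cite{St,KRZ}.

\begin{corollary}
Let $C$ be a very general curve of genus $g\geq3$, and let $\Gamma$ be a subgroup of rank $\rho\leq g-3$ of its Jacobian. For $0<k<g$, let $W_k$ be any translate of the image of the $k$-th symmetric power $C^{(k)}$. Then
\[
|W_k\cap\Gamma|\ \leq\ (g+\rho+1)^k\,\frac{\binom{2g-2}{k}}{\binom{g-1}{k}} .
\]
In particular, any Abel--Jacobi image of $C$ contains at most $2(g+\rho+1)$ points of $\Gamma$.
\end{corollary}

\begin{proof}
The Jacobian is Hodge generic and has $3g-3$ moduli. The one-form on $C^{(k)}$ induced by $\omega\in H^0(C,\Omega^1_C)$ vanishes exactly at the divisors of degree $k$ contained in the divisor of $\omega$. Every zero of $\omega$ on the smooth locus of $W_k$ is the image of such a divisor. Hence $\delta(W_k)\leq\binom{2g-2}{k}$, and Theorem~\ref{thm:rank} applies.
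\end{proof}

\end{document}
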